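# Sharp small ball estimates for Hermite sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the logarithmic order of the small ball probabilities of the anisotropic $d$-parameter Hermite sheet of order $q$, for all $d$ and $q$, all Hurst vectors and all $L^p$ norms with $1\le p\le\infty$. The rate depends on the smallest Hurst index and on its multiplicity, but not on $q$. In the uniform norm it therefore coincides with the rate for the fractional Brownian sheet. The upper bound, which is uniform over the centre of the ball, is proved by decoupling. The lower bound is proved by a change of measure with feedback that acts only on $q$th moments. As an application, we obtain Chung's law of the iterated logarithm for Hermite sheets and for partial sums of nonlinear functionals of long-range dependent Gaussian fields.

## 1. Introduction

The small ball problem asks how unlikely it is that a random function stays close to zero. It goes back to Chung's law of the iterated logarithm [5]. For Gaussian processes there is by now an extensive theory, surveyed in [15], which is tied to approximation theory by the theorem of Kuelbs and Li [13].

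The problem is particularly delicate for the *fractional Brownian sheet* (fBs) $B_H$ on $[0,1]^d$. Let $h$ be the smallest component of the Hurst vector $H$, let $m$ be the number of components equal to $h$, and write $\phi(\varepsilon):=-\log\mathbf P(\|B_H\|_\infty\le\varepsilon)$. The following is known as $\varepsilon\to0$.

(a) If $m=1$, then $\phi(\varepsilon)\asymp\varepsilon^{-1/h}$. See [18, 20] for $d=1$ and [17] for general $d$.

(b) If $d=m=2$, then $\phi(\varepsilon)\asymp\varepsilon^{-1/h}|\log\varepsilon|^{1+1/h}$. This is due to Talagrand [21] for $h=\frac12$ and to Belinsky and Linde [2] in general.

(c) If $m\ge2$, then $\phi(\varepsilon)\asymp\varepsilon^{-1/h}|\log\varepsilon|^{m-1+m/(2h)}$. The upper bound on $\phi$ is from [9, 14]. For $m\geq3$ the lower bound was a long-standing problem (see [3]), recently solved by Bilyk, Neumayer and Ullrich [4]. Wengiel [24] gives another proof for the Brownian sheet.

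Under long-range dependence, the natural non-Gaussian counterpart of the fBs is the *Hermite sheet* [6]. It has the covariance of an fBs but belongs to the $q$th Wiener chaos, and for $q=2$ it is called the Rosenblatt sheet. Hermite processes and sheets are the limits in the non-central limit theorems for nonlinear functionals of Gaussian fields [8, 19, 23].

The Gaussian tools behind (a)–(c) are not available when $q\ge2$. The law is not log-concave, it need not be symmetric, and the increments have tails of order $\exp(-cx^{2/q})$. Beyond the Gaussian case, sharp rates are known for fractional stable processes [16]. For one-parameter Hermite processes there are lower bounds on local oscillations [1, 12]. We know of no sharp two-sided small ball estimate in the literature for any $q\ge2$.

Our first main result, Theorem 2.1, bounds the probability that a Hermite sheet lies in a ball with arbitrary centre. We embed $q$ independent families of Gaussian variables in the sheet and apply a decoupling inequality of the type used in [7, 10]. This leaves a conditionally Gaussian sum of functions supported on dyadic rectangles. To estimate it, we extend the probabilistic small ball inequality of [4] to functions of arbitrary form.

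Our second main result, Theorem 2.2, is the matching lower bound for centred balls. We reveal the underlying noise scale by scale and change the $q$th moments of some of its coordinates, leaving their lower moments intact. This gives the sheet an explicit drift that is *linear* in the perturbation. We use the drift as a feedback control which cancels both the coarse fluctuations and the rare large fine ones. What remains is a sum of martingales with bounded differences, so the heavy tails do not affect the rate.

As an application, we prove Chung's law of the iterated logarithm for Hermite sheets. We then transfer it to partial sums of square integrable functions of the increments of an fBs.

Section 2 contains the definitions, the main results and some representations of the sheet. Theorems 2.1 and 2.2 are proved in Sections 3 and 4, respectively, and the application is given in Section 5.

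## 2. Preliminaries and main results

### 2.1. Notation

Fix $d,q\in\mathbb N$, $H\in(\frac12,1)^d$ and $p\in[1,\infty]$. After relabelling, $h=H_1=\dots=H_m<H_\nu$ for $\nu>m$. The letters $c,C$ denote positive constants depending only on $d,q,H,p$, unless stated otherwise.

For vectors, $|j|:=\sum_\nu|j_\nu|$ and $\mathbf 1:=(1,\dots,1)$. Inequalities, maxima $j\vee k$ and the parts $j_\pm$ are taken coordinatewise. For $j\in\mathbb N_0^d$, let $\mathscr D_j$ be the partition of $[0,1)^d$ into dyadic rectangles with sides $2^{-j_\nu}$. We call $j$ their *shape*.

We write $\|\cdot\|_p$ for the norm of $L^p([0,1]^d)$, and $\mathscr C_0$ for the continuous functions on $[0,1]^d$ that vanish whenever a coordinate is zero. The rectangular increment of $F\in\mathscr C_0$ over $R$ is $F(R)$. For kernels, $\Sigma\preceq\Sigma'$ means that $\Sigma'-\Sigma$ is positive semidefinite. This relation is preserved by tensor products of positive semidefinite kernels.

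The standard Gaussian measure is $\gamma$, and $P_a$ is the monic Hermite polynomial of degree $a$. For a multi-index $\beta$, we put $P_\beta(\xi):=\prod_iP_{\beta_i}(\xi_i)$.

### 2.2. The Hermite sheet

Let $\mathscr W$ be a white noise on $\mathbb R^d$, with multiple Wiener integrals $I_q$. Put $\alpha_\nu:=2(1-H_\nu)/q$ and
$$g(y,u):=c_g\prod_{\nu=1}^d(y_\nu-u_\nu)_+^{-(1+\alpha_\nu)/2},\qquad K(y):=\prod_{\nu=1}^d|y_\nu|^{-\alpha_\nu},$$
where $c_g$ is chosen so that $\int g(y,u)g(y',u)\,du=K(y-y')$. We also regard $K$ as the kernel $K(y-y')$. Up to a constant factor, the Hermite sheet of [6] is
$$Z(t):=I_q\Big(\int_{[0,t)}g(y,\cdot)^{\otimes q}\,dy\Big),\qquad t\in\mathbb R_+^d.$$
For $R\in\mathscr D_j$,
$$\mathbf E[Z(R)^2]=q!\iint_{R\times R}K^q=C\,4^{-j\cdot H}.\tag{2.1}$$
By hypercontractivity and Kolmogorov's criterion, we may take $Z$ continuous. The field $Z_T(t):=T^{-|H|}Z(Tt)$ is the Hermite sheet built from the white noise $T^{-d/2}\mathscr W(T\,\cdot)$.

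### 2.3. Small ball estimates

Define
$$\kappa:=\begin{cases}m/2,&p=\infty\text{ and }m\ge2,\\ (m-1)/2,&\text{otherwise,}\end{cases}\qquad \Phi(\varepsilon):=\varepsilon^{-1/h}|\log\varepsilon|^{\,m-1+\kappa/h}.$$

**Theorem 2.1 (Upper bound).** *For all sufficiently small $\varepsilon>0$,*
$$\sup_{F\in L^p([0,1]^d)}\mathbf P(\|Z-F\|_p\le\varepsilon)\le e^{-c\Phi(\varepsilon)}.$$

**Theorem 2.2 (Lower bound).** *For all sufficiently small $\varepsilon>0$,*
$$\mathbf P(\|Z\|_p\le\varepsilon)\ge e^{-C\Phi(\varepsilon)}.$$

**Remark 2.3.** (1) If $d\ge2$ and $H=(h,\dots,h)$, the theorems give, for every order $q$,
$$-\log\mathbf P(\|Z\|_\infty\le\varepsilon)\asymp\varepsilon^{-1/h}|\log\varepsilon|^{\,d-1+d/(2h)}.$$
If $m=1$, the rate is $\varepsilon^{-1/h}$ in every $L^p$ norm.

(2) Together, the theorems give a substitute for Anderson's inequality: no centre is better than the origin, up to a constant in the exponent.

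(3) We will work along the scale
$$\varepsilon\asymp2^{-hn}n^\kappa,\qquad\text{for which}\qquad\Phi(\varepsilon)\asymp2^nn^{m-1}.\tag{2.2}$$

### 2.4. Representations of the sheet

For $T\ge1$, let $g_T(y,\cdot)$ be the average of $g(z,\cdot)$ over $z$ in the cube of the grid $T^{-1}\mathbb Z^d$ that contains $y$. Define $Z^{[T]}$ like $Z$, with $g_T$ in place of $g$.

**Lemma 2.4 (Discretization).** *For every rectangle $R\subset[0,1]^d$,*
$$\mathbf E[Z^{[T]}(R)^2]\le C\iint_{R\times R}K^q,\qquad \mathbf E[(Z^{[T]}(R)-Z(R))^2]\le CT^{-c}.$$

*Proof.* Let $\bar K(y,y')$ be either $\int g_T(y,\cdot)g_T(y',\cdot)$ or $\int g_T(y,\cdot)g(y',\cdot)$. It is a product over $\nu$ of averages of $|z-z'|^{-\alpha_\nu}$. Each average is at most $C|y_\nu-y_\nu'|^{-\alpha_\nu}$. When $|y_\nu-y'_\nu|\ge4/T$, it equals $|y_\nu-y_\nu'|^{-\alpha_\nu}$ up to a relative error $C/(T|y_\nu-y'_\nu|)$. Hence, for $0<\epsilon<2h-1$,
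$$\bar K\le CK,\qquad|\bar K^q-K^q|\le CK^q\sum_\nu(T|y_\nu-y_\nu'|)^{-\epsilon}.\tag{2.3}$$
The last expression is integrable, since $q\alpha_\nu+\epsilon<1$. Both claims follow from the isometry of $I_q$. ∎

A countable family $(\varphi_i)$ of bounded functions on $[0,1]^d$ is called an *expansion* of a kernel $\Sigma$ if $\sum_i(\int\varphi_if)^2=\iint\Sigma\,(f\otimes f)$ for all bounded $f$.

**Lemma 2.5 (Series representation).** (a) *If $(\varphi_i)$ is an expansion of $K$ and the $\xi_i$ are independent standard Gaussian variables, then the $L^2$-convergent series*
$$\sum_{|\beta|=q}\frac{q!}{\beta!}\,P_\beta(\xi)\int_{[0,t)}\varphi^\beta\tag{2.4}$$
*has the same finite-dimensional laws as $Z$ on $[0,1]^d$.*

(b) *Every finite family of bounded functions with $\sum_i\varphi_i\otimes\varphi_i\preceq K$ can be completed to an expansion of $K$.*

*Proof.* (a) Let $T$ be a power of two, and let $\varphi_{i,T}$ be obtained by averaging $\varphi_i$ over the grid cubes. The Gaussian fields $I_1(g_T(y,\cdot))$ and $\sum_i\xi_i\varphi_{i,T}(y)$, indexed by $(T,y)$, have the same covariance. By the multinomial formula for Wick powers, the fields $Z^{[T]}$ are jointly distributed as (2.4) with $\varphi_{i,T}$ in place of $\varphi_i$. These series converge in $L^2$ as $T\to\infty$, by Lemma 2.4. Each coefficient converges to the one in (2.4), since $\varphi_{i,T}\to\varphi_i$ boundedly almost everywhere.

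(b) The kernel $K-\sum_i\varphi_i\otimes\varphi_i$ defines a compact nonnegative operator on $L^2([0,1]^d)$. An eigenfunction $\varphi$ with positive eigenvalue is a multiple of $K*\varphi$ plus a bounded function. Since $K\in L^b_{\rm loc}$ for some $b>1$, finitely many applications of Young's inequality show that $\varphi$ is bounded. We add these eigenfunctions, suitably normalized. ∎

We will verify the relation $\preceq$ in dimension one by the following consequence of the Plancherel and Cauchy–Schwarz inequalities. If a convolution kernel $\Sigma$ has positive Fourier transform, then
$$\int\frac{|\sum_ix_i\widehat{v_i}|^2}{\widehat\Sigma}\le C\sum_ix_i^2\ \text{ for all }x\quad\Longrightarrow\quad\sum_iv_i\otimes v_i\preceq C'\Sigma.\tag{2.5}$$

Next, we expand a function in terms of its dyadic increments. Let $N$ be the $(q+1)$-fold convolution of $1_{[0,1)}$. It is a Lipschitz probability density, positive on $(0,q+1)$, and it vanishes to order $q$ at the endpoints. Thus $N^{1/q}$ is Lipschitz.

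For $I=[i2^{-a},(i+1)2^{-a})\subset[0,1)$, with dyadic parent $\hat I$, set
$$N_I(y):=N(2^ay-i),\qquad\Theta_I(t):=2^a\int_0^tN_I,\qquad\Lambda_I:=\Theta_I-\Theta_{\hat I},$$
where $\Theta_{\hat I}:=0$ if $a=0$. Let $I^*:=[(i-1)2^{-a},(i+2q+2)2^{-a}]$. For rectangles, define $N_R,\Theta_R,\Lambda_R$ and $R^*$ as products. For a given shape, the sets $R^*$ have bounded overlap.

**Lemma 2.6 (Expansion by increments).** *Let $R\in\mathscr D_j$.*

(a) *We have $|\Lambda_R|\le1_{R^*}$ and $|\partial_\nu\Lambda_R|\le2^{j_\nu}1_{R^*}$.*

(b) *For every $l\ge j$, there are numbers $b_{R,Q}$ with $|b_{R,Q}|\le2^{|j|}1_{\{Q\subset R^*\}}$ such that*
$$\Lambda_R(t)=\sum_{Q\in\mathscr D_l}b_{R,Q}\int_{[0,t)}N_Q,\qquad t\in[0,1]^d.$$

(c) *For $F\in\mathscr C_0$, the sums $\sum_{j\le a\mathbf 1}\sum_{R\in\mathscr D_j}F(R)\Lambda_R$ converge uniformly to $F$ as $a\to\infty$.*

(d) *If a random $F\in\mathscr C_0$ satisfies $\|F(R)\|_{L^2(\mathbf P)}\le C\min(\Delta,2^{-j\cdot H})$ for all $j$ and $R\in\mathscr D_j$, then $\mathbf E\|F\|_\infty\le C'\Delta^c$.*

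*Proof.* The function $\Theta_I$ increases from $0$ to $1$ across the support of $N_I$, with slope at most $2^a$. This gives (a).

For (b), iterate the refinement equation $N(y)=2^{-q}\sum_i\binom{q+1}{i}N(2y-i)$. Its even and its odd coefficients each sum to one. So on $[0,1]$, the function $N_I$ is a combination, with coefficients in $[0,1]$, of those $N_J$ of a given finer scale whose supports lie in that of $N_I$.

The sum in (c) telescopes to $\sum_{Q\in\mathscr D_{a\mathbf 1}}F(Q)\Theta_Q(t)$. This equals $\mathbf E\,F(2^{-a}(\lfloor2^at-S\rfloor+\mathbf 1)_+)$, where $S$ has independent coordinates with density $N$. Uniform continuity gives (c).

By (a) and (c),
$$\mathbf E\|F\|_\infty\le C\sum_j\mathbf E\max_{R\in\mathscr D_j}|F(R)|\le C\sum_j2^{|j|/2}\min(\Delta,2^{-h|j|}).$$
Since $h>\frac12$, this proves (d). ∎

## 3. The upper bound

### 3.1. Gaussian sums of localized functions

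In this subsection we work on $[0,1)^m$. For smooth tensor product functions, $p=\infty$ and $m\geq2$, the next result is Theorem 2.1 of [4]. We follow that paper in using an exponential average and in grouping pairs of points by their dyadic hull. We conclude with Talagrand's transport inequality in place of Ehrhard's inequality. The two test functions below are Gaussian analogues of the Riesz products of Halász [11].

**Proposition 3.1 (Gaussian estimate).** *Let $b>0$ and $n\geq1$. Let $a_R$ be Borel functions, indexed by the dyadic rectangles of volume $2^{-n}$, such that*
$$|a_R|\le1_R,\qquad\sum_R\|a_R\|_2^2\ge bn^{m-1}.$$
*If $G:=\sum_R\xi_Ra_R$ with independent standard Gaussian $\xi_R$, then*
$$\mathbf P(\|G\|_p\le cn^\kappa)\le\exp(-c2^nn^{m-1}),$$
*where $c>0$ depends only on $m$ and $b$.*

*Proof.* It suffices to treat the case $p=\infty$, $m\ge2$ and the case $p=1$. Let $\Sigma(x,y):=\sum_Ra_R(x)a_R(y)$. In these two cases we put, respectively,
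$$\theta^2:=\tfrac14(2n)^{2-m},\qquad w(x):=\sinh(\theta G(x))\,e^{-\theta^2\Sigma(x,x)/2},$$
$$\theta^2:=\tfrac14(2n)^{1-m},\qquad w(x):=\sin(\theta G(x))\,e^{\theta^2\Sigma(x,x)/2}.$$
Let $p'$ be the conjugate exponent. Since $\Sigma(x,x)\le(2n)^{m-1}$, direct Gaussian computations give in both cases
$$\mathbf E\|w\|_{p'}\le2,\qquad\mathbf E[w(x)G(x)]=\theta\Sigma(x,x),\qquad\mathbf E[w(x)w(y)]=\sinh(\theta^2\Sigma(x,y)).$$

Suppose that the smallest dyadic rectangle containing $x$ and $y$ has volume $2^{-n-s}$. If $s<0$, then $\Sigma(x,y)=0$. If $s\geq0$, then
$$|\Sigma(x,y)|\le(\min(s,n)+1)^{m-1},\qquad\text{so}\qquad\theta^2|\Sigma(x,y)|\le(s+1)/4.$$
Such pairs have measure at most $(n+s+1)^{m-1}2^{-n-s}$. The vector $z:=(\int wa_R)_R$ therefore satisfies, in the Euclidean norm,
$$\mathbf E\|z\|^2=\iint\Sigma\sinh(\theta^2\Sigma)\le\theta^2\iint\Sigma^2e^{\theta^2|\Sigma|}\le C\theta^2n^{m-1}2^{-n}.$$

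Let $\rho:=\theta bn^{m-1}/4\asymp n^\kappa$. Let $\mathscr K$ be the set of coefficient vectors for which $\|G\|_p\le\rho$, and let $D$ be the Euclidean distance from $\xi$ to $\mathscr K$. Comparing $\xi$ with its nearest point in $\mathscr K$ gives
$$\int wG\le\rho\|w\|_{p'}+D\|z\|.$$
Taking expectations,
$$\theta bn^{m-1}\le2\rho+C\theta(n^{m-1}2^{-n})^{1/2}(\mathbf ED^2)^{1/2},$$
so $\mathbf ED^2\ge c2^nn^{m-1}$.

Talagrand's inequality [22] states that the squared quadratic Wasserstein distance from a law to the standard Gaussian law is at most twice their relative entropy. Applied to the law of $\xi$ conditioned on $\mathscr K$, it gives $\mathbf ED^2\le-2\log\mathbf P(\xi\in\mathscr K)$. ∎

### 3.2. Decoupling

Let $B\ge q$ be an integer, to be fixed below, and let $n$ be a multiple of $B$. Let $\mathscr R$ be the family of dyadic rectangles in $[0,1)^m$ whose shape $j$ satisfies $j\in(B\mathbb N_0)^m$ and $|j|=n$. Then $\#\mathscr R\asymp2^nn^{m-1}$.

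Let $\varrho_a(y):=(-1)^{\lfloor2^ay\rfloor}$. For $1\le i\le q$ and a dyadic interval $I$ of length $2^{-a}$, put $w^i_I:=\varrho_{a+i}1_I$. For $R\in\mathscr R$, put
$$w_R^i(y):=\prod_{\nu\le m}w^i_{R_\nu}(y_\nu),\qquad\varphi^i_R:=c_12^{n\alpha_1/2}w_R^i.$$
We view these also as functions on $[0,1]^d$, constant in the last $d-m$ coordinates.

**Lemma 3.2 (Embedding).** *If $c_1>0$ is small enough, independently of $n$ and $B$, then $\sum_{i,R}\varphi_R^i\otimes\varphi_R^i\preceq K$.*

*Proof.* By tensorization, it suffices to show, for $\alpha\in(0,1)$ and each $i$, that
$$\sum_I|I|^{-\alpha}w_I^i\otimes w_I^i\preceq C|y-y'|^{-\alpha}\qquad\text{and}\qquad1\otimes1\preceq C|y-y'|^{-\alpha}$$
on $[0,1]$. For this kernel, the integral in (2.5) is a multiple of the squared norm of the homogeneous Sobolev space $\dot H^\sigma$, where $\sigma:=(1-\alpha)/2$.

If $v$ is constant on the dyadic intervals of length $2^{-a-q}$, then
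$$\|v(\cdot+z)-v\|_2^2\le C\min(1,2^a|z|)\|v\|_2^2.$$
Integrating against $|z|^{-1-2s}dz$ gives $\|v\|_{\dot H^s}\le C_s2^{as}\|v\|_2$ for $0<s<\frac12$. Taking $v=1_{[0,1)}$ proves the second claim.

For the first, let $v_a:=2^{a\alpha/2}\sum_{|I|=2^{-a}}x_Iw_I^i$ and $X_a^2:=\sum_{|I|=2^{-a}}x_I^2$, so that $\|v_a\|_2=2^{-a\sigma}X_a$. For $a\le a'$ and small $\epsilon>0$,
$$|\langle v_a,v_{a'}\rangle_{\dot H^\sigma}|\le\|v_a\|_{\dot H^{\sigma+\epsilon}}\|v_{a'}\|_{\dot H^{\sigma-\epsilon}}\le C2^{-\epsilon(a'-a)}X_aX_{a'}.$$
Hence $\|\sum_av_a\|_{\dot H^\sigma}^2\le C\sum_aX_a^2$, and (2.5) applies. ∎

Let $\zeta^i_R$, for $1\le i\le q$ and $R\in\mathscr R$, be independent variables with the following laws. Each $\zeta_R^1$ is $N(0,2)$. For $i\ge2$, $\zeta^i_R$ is distributed as the difference of two standard Gaussian variables that are conditionally independent given their common integer part. In particular, $|\zeta_R^i|\le1$ for $i\ge2$. Define
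$$G(t):=2^n\int_{[0,t)}\prod_{i=1}^q\Big(\sum_{R\in\mathscr R}\zeta_R^iw_R^i\Big),\qquad t\in[0,1)^m.$$

**Lemma 3.3 (Decoupling).** *For all $F\in L^p$ and $\varepsilon>0$,*
$$\mathbf P(\|Z-F\|_p\le\varepsilon)^{2^q}\le\mathbf P(\|G\|_p\le C2^{hn}\varepsilon).$$

*Proof.* Complete the $\varphi_R^i$ to an expansion of $K$ and represent $Z$ by (2.4). Let $\xi^i:=(\xi^i_R)_R$ be the variables attached to the $\varphi^i_R$. Let $\mathscr G$ be generated by all the other variables and by the integer parts of the $\xi_R^i$ with $i\ge2$. Given $\mathscr G$, the vectors $\xi^1,\dots,\xi^q$ are independent.

Take two conditionally independent copies $\xi^{i,0},\xi^{i,1}$ of each vector. For $\omega\in\{0,1\}^q$, let $Z^\omega$ be the sheet computed from $\xi^{1,\omega_1},\dots,\xi^{q,\omega_q}$ and the other variables. Apply the conditional Cauchy–Schwarz inequality once for each $i$, and then Jensen's inequality. This gives
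$$\mathbf P(\|Z-F\|_p\le\varepsilon)^{2^q}\le\mathbf P(\|Z^\omega-F\|_p\le\varepsilon\text{ for all }\omega).$$

On the last event, $\|\sum_\omega(-1)^{|\omega|}Z^\omega\|_p\le2^q\varepsilon$. A term of (2.4) survives in this alternating sum only if it contains a variable from each $\xi^i$. As its degree is $q$, it is then a product of exactly one variable from each. With $\zeta^i:=\xi^{i,0}-\xi^{i,1}$, we obtain
$$\sum_\omega(-1)^{|\omega|}Z^\omega(t)=q!\,c_1^q\,2^{-hn}\,t_{m+1}\cdots t_d\;G(t_1,\dots,t_m),$$
and the assertion follows. ∎

### 3.3. Proof of Theorem 2.1

Write $G=\sum_R\zeta_R^1a_R$, where
$$a_R(t):=2^n\sum_{R_2,\dots,R_q\in\mathscr R}\zeta^2_{R_2}\cdots\zeta^q_{R_q}\int_{[0,t)}w_R^1w_{R_2}^2\cdots w_{R_q}^q.$$
Consider a term in which $R_1:=R,R_2,\dots,R_q$ have shapes $j^1,\dots,j^q$ and non-empty intersection $R_\cap$. The shape of $R_\cap$ is $j^\vee:=j^1\vee\dots\vee j^q$.

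Fix $\nu$ and put $a:=j_\nu^\vee$. Since $B\ge q$, the factors with $j^i_\nu<a$ are constant on the $\nu$th side of $R_\cap$. The remaining factors form a non-empty product of distinct functions $\varrho_{a+i}$, which has mean zero on that side. The integral is therefore bounded by $2^{-|j^\vee|}1_{R_\cap}(t)$. In particular, for given $t$ and given shapes, at most one term is non-zero.

If all the shapes are equal, then all the rectangles equal $R$. The corresponding term is $\zeta_R^2\cdots\zeta_R^q\,a_R^0$, where $a_R^0$ is deterministic, $|a_R^0|\le1_R$ and $\|a_R^0\|_2=c_22^{-n/2}$. Here $c_2\in(0,1]$ depends only on $q$ and $m$.

For the other terms, the equalities $|j^i|=n$ imply
$$|j^\vee|-n\ge\tfrac12\max_i|j^i-j^1|\ge\frac1{2q}\sum_i|j^i-j^1|.$$
Their total contribution is thus at most $e_B1_R$ in absolute value, where
$$e_B:=\Big(\sum_{u\in(B\mathbb Z)^m}2^{-|u|/(2q)}\Big)^{q-1}-1\xrightarrow[B\to\infty]{}0.$$
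Fix $B$ such that $e_B\le2^{-q-1}c_2$. Then $|a_R|\le2\cdot1_R$. Moreover, $\|a_R\|_2\ge2^{-q-1}c_22^{-n/2}$ whenever $|\zeta_R^2\cdots\zeta_R^q|\ge2^{-q}$.

The latter events are independent and have the same positive probability. By Hoeffding's inequality, $\sum_R\|a_R\|_2^2\ge cn^{m-1}$ outside an event of probability at most $\exp(-c2^nn^{m-1})$. Apply Proposition 3.1 to the functions $a_R/2$, conditionally on $\zeta^2,\dots,\zeta^q$, with $a_R:=0$ for $R\notin\mathscr R$. Together with Lemma 3.3, this gives
$$\sup_F\mathbf P(\|Z-F\|_p\le c2^{-hn}n^\kappa)^{2^q}\le2\exp(-c2^nn^{m-1})$$
for every positive multiple $n$ of $B$. The theorem follows from (2.2). ∎

## 4. The lower bound

### 4.1. Scale decomposition and controls

Let $J_0:=(0,1]$ and $J_a:=(2^{a-1},2^a]$ for $a\ge1$. For $k\in\mathbb N_0^d$, define
$$K^\nu_a(y):=\frac1{\Gamma(\alpha_\nu)}\int_{J_a}e^{-s|y|}s^{\alpha_\nu-1}\,ds,\qquad K_k(y):=\prod_\nu K^\nu_{k_\nu}(y_\nu).$$
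These kernels are continuous, nonnegative and positive semidefinite, and $\sum_kK_k=K$.

**Lemma 4.1 (Splines at each scale).** *There is $c_0>0$ such that the functions $\psi_Q:=c_02^{k\cdot\alpha/2}N_Q^{1/q}$, $Q\in\mathscr D_k$, satisfy*
$$\sum_{Q\in\mathscr D_k}\psi_Q\otimes\psi_Q\preceq K_k\qquad\text{for every }k.$$

*Proof.* By tensorization, we may work in one dimension. The Fourier transform of $e^{-s|y|}$ is $2s/(s^2+\omega^2)$, so
$$\widehat{K_a^\nu}(\omega)\ge\frac{c2^{a(1+\alpha_\nu)}}{4^a+\omega^2}.$$
Since $N^{1/q}$ is Lipschitz with compact support, the function $v:=\sum_{|I|=2^{-a}}x_IN_I^{1/q}$ satisfies $4^a\|v\|_2^2+\|v'\|_2^2\le C2^a\sum_Ix_I^2$ on $\mathbb R$. Now apply (2.5). ∎

By Mercer's theorem, the $\psi_Q$ with $Q\in\mathscr D_k$ can be completed to a uniformly convergent expansion of $K_k$. The union of these expansions is an expansion of $K$. From now on, $Z$ is the continuous modification of the series (2.4), defined on the product space of the variables $\xi$. We say that a variable has shape $k$ if it belongs to the expansion of $K_k$, and we write $\xi_Q$ for the variable attached to $\psi_Q$.

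Enumerate the shapes so that $|k|$ is nondecreasing. Let $\mathscr F_{k-}$ be generated by the variables whose shape precedes $k$, and let $\mathscr F_k$ also include those of shape $k$. Put
$$Z_k:=\mathbf E[Z\mid\mathscr F_k]-\mathbf E[Z\mid\mathscr F_{k-}].$$
This is the part of (2.4) in which the last shape to occur is $k$.

The polynomials $P_0,\dots,P_q$ are linearly independent on $[-1,1]$. Hence there is a bounded function $\chi$ with
$$\int\chi P_a\,d\gamma=0\quad(0\le a<q),\qquad\int\chi P_q\,d\gamma=1.$$
A *control* is a family $(\tau_Q)$ such that $\tau_Q$ is $\mathscr F_{k-}$-measurable for $Q\in\mathscr D_k$ and $|\tau_Q|\le\tau_*:=1/(2\sup|\chi|)$.

A control defines a probability measure $\widetilde{\mathbf P}$ as follows. Given $\mathscr F_{k-}$, the variables of shape $k$ are independent. Each $\xi_Q$ has law $(1+\tau_Q\chi)\gamma$, and the other variables have law $\gamma$. On each $\mathscr F_k$, the measures $\widetilde{\mathbf P}$ and $\mathbf P$ have bounded densities with respect to each other. The chain rule for relative entropy gives
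$$\operatorname{Ent}(\widetilde{\mathbf P}\mid\mathbf P)\le C\sum_Q\widetilde{\mathbf E}[\tau_Q^2].\tag{4.1}$$

Under $\widetilde{\mathbf P}$, a factor $P_a(\xi)$ of shape $k$ with $1\le a<q$ has conditional mean zero given $\mathscr F_{k-}$. Only the terms $P_q(\xi_Q)$ therefore contribute to the conditional mean of $Z_k$. Since $q\alpha/2=\mathbf 1-H$,
$$A_k(t):=\widetilde{\mathbf E}[Z_k(t)\mid\mathscr F_{k-}]=c_0^q\,2^{k\cdot(\mathbf 1-H)}\sum_{Q\in\mathscr D_k}\tau_Q\int_{[0,t)}N_Q.\tag{4.2}$$
We write $D_k:=Z_k-A_k$.

### 4.2. A moment bound

For $u\in\mathbb Z^d$, let
$$\delta(u):=2^{-u_+\cdot(H-\frac12\mathbf 1)-u_-\cdot\alpha/2},$$
and fix $\eta>0$ such that $\delta(u)\le2^{-2\eta|u|}$ for all $u$.

**Lemma 4.2 (Moment bound).** *For every $b\ge2$, every control, all shapes $j,k$ and every $R\in\mathscr D_j$,*
$$\|D_k(R)\|_{L^b(\widetilde{\mathbf P})}\le C_b\,2^{-j\cdot H}\delta(k-j).$$

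*Proof.* We first estimate $Z_k(R)$ under $\mathbf P$. Let $K_{k-}$ be the sum of the kernels whose shape precedes $k$. Orthogonality in (2.4) gives
$$\mathbf E[Z_k(R)^2]=q!\iint_{R\times R}\big((K_{k-}+K_k)^q-K_{k-}^q\big)\le q\,q!\iint_{R\times R}K_kK^{q-1}.$$
The last integral factorizes over the coordinates. For $|y|\le1$, we have $K_a^\nu(y)\le C2^{a\alpha_\nu}e^{-2^{a-1}|y|}$. So the $\nu$th factor is at most

- $C2^{k_\nu\alpha_\nu}2^{-j_\nu(2-(q-1)\alpha_\nu)}$ if $k_\nu\le j_\nu$;
- $C2^{-j_\nu}2^{-k_\nu(1-q\alpha_\nu)}$ if $k_\nu>j_\nu$.

Using $q\alpha_\nu=2-2H_\nu$, we get
$$\|Z_k(R)\|_{L^2(\mathbf P)}\le C2^{-j\cdot H}\delta(k-j).\tag{4.3}$$

Define $\widetilde P_\beta(\xi)$ like $P_\beta(\xi)$, except that $P_q(\xi_Q)$ is replaced by $P_q(\xi_Q)-\tau_Q$. We claim that, for $0\le a\le q$ and all finite sums,
$$\Big\|\sum_{|\beta|=a}c_\beta\widetilde P_\beta(\xi)\Big\|_{L^b(\widetilde{\mathbf P})}\le C_b\Big(\sum_\beta c_\beta^2\Big)^{1/2}.\tag{4.4}$$
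This is trivial for $a=0$, and we argue by induction on $a$.

List the variables involved as $\xi_1,\xi_2,\dots$, respecting the order of the shapes. Group the terms by their last variable and its degree. The sum becomes
$$\sum_{e=1}^a\sum_i\widetilde P_e(\xi_i)W_{i,e},$$
where $W_{i,e}$ is a sum of the same type, of degree $a-e$, in $\xi_1,\dots,\xi_{i-1}$. Condition on these variables and on all variables whose shape precedes that of $\xi_i$. Then $\widetilde P_e(\xi_i)$ has mean zero, and the law of $\xi_i$ is at most $2\gamma$. By the inequalities of Burkholder and Minkowski, the norm of the inner sum is at most $C_b(\sum_i\|W_{i,e}\|_{L^b(\widetilde{\mathbf P})}^2)^{1/2}$. This proves (4.4).

If $Z_k(R)=\sum_\beta c_\beta P_\beta(\xi)$, then $D_k(R)=\sum_\beta c_\beta\widetilde P_\beta(\xi)$, with convergence in $L^2(\widetilde{\mathbf P})$. Also, $\sum_\beta c_\beta^2\le\mathbf E[Z_k(R)^2]$. The lemma follows from (4.3), (4.4) and Fatou's lemma. ∎

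We now cut each increment into bounded pieces. Let $R\in\mathscr D_j$, $\sigma:=2^{-j\cdot H}\delta(k-j)$ and $Y:=D_k(R)/\sigma$. Put
$$Y_0:=Y1_{\{|Y|\le1\}},\qquad Y_r:=Y1_{\{2^{r-1}<|Y|\le2^r\}}\quad(r\ge1),$$
$$D_{k,r,R}:=\sigma\big(Y_r-\widetilde{\mathbf E}[Y_r\mid\mathscr F_{k-}]\big).$$
These variables are $\mathscr F_k$-measurable, have conditional mean zero given $\mathscr F_{k-}$, and sum over $r$ to $D_k(R)$. By Lemma 4.2, for every $b>0$,
$$|D_{k,r,R}|\le2^{r+1}\sigma,\qquad\|D_{k,r,R}\|_{L^2(\widetilde{\mathbf P})}\le C_b2^{-br}\sigma.\tag{4.5}$$

For a triple $(j,u,r)\in\mathbb N_0^d\times\mathbb Z^d\times\mathbb N_0$ with $j+u\ge0$, define
$$V_{j,u,r}:=\sum_{R\in\mathscr D_j}D_{j+u,r,R}\,\Lambda_R.$$
Set $V_{j,u,r}:=0$ if $j+u\not\ge0$. Since $h>\frac12$, Lemma 2.6(a) and (4.5) give
$$\sum_{j,u,r}\widetilde{\mathbf E}\|V_{j,u,r}\|_\infty\le C\sum_{j,u,r}2^{|j|/2-j\cdot H}\delta(u)2^{-r}<\infty.\tag{4.6}$$

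### 4.3. The feedback control

We divide the shapes into layers
$$\mathscr J_s:=\{j: s-1\le\tfrac12(|j|+j\cdot H/h)<s\},\qquad s\in\mathbb N.$$
Given $(j_\nu)_{\nu>m}$, a layer determines $j_1+\dots+j_m$, so it contains at most $s^{m-1}$ such shapes. For $j\in\mathscr J_s$ we have $|j|\le s-c\sum_{\nu>m}j_\nu$ and $j\cdot H\ge h(s-1)+c\sum_{\nu>m}j_\nu$. Consequently,
$$\sum_{j\in\mathscr J_s}2^{|j|}\le C2^ss^{m-1},\qquad\sum_{j\in\mathscr J_s}2^{-e\,j\cdot H}\le C2^{-ehs}s^{m-1}\quad(e=1,2).\tag{4.7}$$

Fix $n\in\mathbb N$. A triple $(j,u,r)$ with $j+u\geq0$ is *selected* if $j\in\mathscr J_s$ for some
$$s\le s(u,r):=n-\eta|u|+4r.$$
We will cancel each selected $V_{j,u,r}$ by the drift at the shape
$$l(j,u,r):=j+u_++L(r+1)\mathbf 1,$$
where $L\in\mathbb N$ is a large constant. For $l=l(j,u,r)$ and $Q\in\mathscr D_l$, put
$$\tau_Q^{j,u,r}:=-c_0^{-q}\,2^{-l\cdot(\mathbf 1-H)}\sum_{R\in\mathscr D_j}D_{j+u,r,R}\,b_{R,Q},$$
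with $b_{R,Q}$ as in Lemma 2.6(b). For $Q\in\mathscr D_l$, let $\tau_Q$ be the finite sum of $\tau_Q^{j,u,r}$ over the selected triples with $l(j,u,r)=l$.

This is a recursive definition. Indeed, $D_{j+u,r,R}$ depends only on the control up to the shape $j+u$, and $|j+u|<|l|$.

**Lemma 4.3 (Entropy cost).** *If $L$ is large enough, independently of $n$, then $(\tau_Q)$ is a control and*
$$\operatorname{Ent}(\widetilde{\mathbf P}\mid\mathbf P)\le C2^nn^{m-1}.$$

*Proof.* Only boundedly many $R\in\mathscr D_j$ satisfy $Q\subset R^*$. The first bound in (4.5) holds by construction, so
$$|\tau_Q^{j,u,r}|\le C2^r\delta(u)2^{-(l-j)\cdot(\mathbf 1-H)}\le C\delta(u)2^{r-L(r+1)(1-h)},$$
with $C$ independent of $L$. For given $l$, the pair $(u,r)$ determines $j$. Summing over $(u,r)$ gives $|\tau_Q|\le\tau_*$ for large $L$. Thus the recursion can be continued indefinitely, and it defines a control. We fix such an $L$.

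The second bound in (4.5) gives
$$\sum_{Q\in\mathscr D_l}\widetilde{\mathbf E}[(\tau_Q^{j,u,r})^2]\le C_b\,2^{|j|}\,4^{-br}\,\delta(u)^2\,2^{(l-j)\cdot(2H-\mathbf 1)}.$$
Now $\delta(u)^22^{u_+\cdot(2H-\mathbf 1)}\le1$. So the right-hand side is at most $C_b2^{|j|}4^{-br}2^{dL(r+1)}$, which is at most $C2^{|j|-8r}$ when $b$ is large.

For fixed $(u,r)$, the map $j\mapsto l(j,u,r)$ is injective. By Minkowski's inequality and (4.7),
$$\Big(\sum_Q\widetilde{\mathbf E}[\tau_Q^2]\Big)^{1/2}\le C\sum_{u,r}2^{-4r}\Big(2^{n-\eta|u|+4r}(n+4r)^{m-1}\Big)^{1/2}\le C(2^nn^{m-1})^{1/2}.$$
It remains to apply (4.1). ∎

**Lemma 4.4 (Residual field).** *For this control, $\widetilde{\mathbf E}\|Z\|_p\le C2^{-hn}n^\kappa$.*

*Proof.* By Lemma 4.3, $\widetilde{\mathbf P}\ll\mathbf P$. Hence $\widetilde{\mathbf P}$-almost surely, $Z\in\mathscr C_0$ and $Z(R)=\sum_kZ_k(R)$ for all dyadic $R$. By (4.2), Lemma 2.6(b) and (4.6), the series
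$$A:=\sum_lA_l=-\sum_{\text{selected}}V_{j,u,r}$$
converges uniformly. The field $M:=Z-A$ belongs to $\mathscr C_0$, and $M(R)=\sum_{k,r}D_{k,r,R}$. Lemma 2.6(c) and (4.6) show that $M$ is the sum of all the $V_{j,u,r}$. Therefore
$$Z=\sum_{u,r}\ \sum_{s>s(u,r)}V^s_{u,r},\qquad V_{u,r}^s:=\sum_{j\in\mathscr J_s}V_{j,u,r}.\tag{4.8}$$

We claim that
$$\widetilde{\mathbf E}\|V_{u,r}^s\|_p\le C2^r\delta(u)2^{-hs}s^\kappa.\tag{4.9}$$
By (4.5), $\|V_{j,u,r}\|_\infty\le C2^r\delta(u)2^{-j\cdot H}$. If $m=1$, then (4.9) follows from (4.7) and the triangle inequality.

Let $m\ge2$. For fixed $u$, $r$ and $t$, the variables $V_{j,u,r}(t)$ are martingale differences when listed in the order of the shapes $j+u$. Azuma's inequality and (4.7) give
$$\widetilde{\mathbf P}(|V_{u,r}^s(t)|>xv)\le2e^{-cx^2},\qquad v:=2^r\delta(u)2^{-hs}s^{(m-1)/2}.$$
This proves (4.9) for $p<\infty$. By Lemma 2.6(a) and (4.7), the function $V^s_{u,r}$ is Lipschitz with constant $C4^sv$. A union bound over a grid of mesh $4^{-s}$ then yields $\widetilde{\mathbf E}\|V_{u,r}^s\|_\infty\le C\sqrt s\,v$, which is (4.9) for $p=\infty$.

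Inserting (4.9) in (4.8), we obtain
$$\widetilde{\mathbf E}\|Z\|_p\le C\sum_{u,r}2^{r-2\eta|u|}\,2^{-h(n-\eta|u|+4r)}(n+4r)^\kappa\le C2^{-hn}n^\kappa,$$
because $\frac12<h<1$. ∎

### 4.4. Proof of Theorem 2.2

By Lemma 4.4 and Markov's inequality, the event $E:=\{\|Z\|_p\le C2^{-hn}n^\kappa\}$ has $\widetilde{\mathbf P}(E)\ge\frac12$ for a suitable $C$. The data processing inequality and Lemma 4.3 give
$$\tfrac12\log\frac1{\mathbf P(E)}\le\operatorname{Ent}(\widetilde{\mathbf P}\mid\mathbf P)+\log2\le C2^nn^{m-1}.$$
The theorem follows from (2.2). ∎

## 5. Application to Chung's law of the iterated logarithm

In this section $p=\infty$, and for large $T$ we put
$$\Psi(T):=T^{|H|}\,\frac{(\log\log\log T)^{h(m-1)+\kappa}}{(\log\log T)^h}.$$

### 5.1. Hermite sheets

**Theorem 5.1 (Chung's law).** *There is a constant $\ell\in(0,\infty)$ such that*
$$\liminf_{T\to\infty}\frac1{\Psi(T)}\sup_{t\in[0,T]^d}|Z(t)|=\ell\qquad\text{almost surely.}$$

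The proof uses the following estimate to separate distant scales. For $M\ge2$, let $Z^M$ be obtained from $Z$ by restricting $g(y,u)$ to $M^{-1}<|u_1|\le M$. Like $Z$, it has a continuous modification.

**Lemma 5.2 (Localization).** *We have $\mathbf E\|Z-Z^M\|_\infty\le CM^{-c}$.*

*Proof.* Let $K'(y,y')$ be the integral of $g(y,u)g(y',u)$ over the discarded values of $u$. Then $0\le K'\le K$, and
$$\mathbf E[(Z-Z^M)(R)^2]\le q\,q!\iint_{R\times R}K'K^{q-1}.$$
This is at most $C4^{-j\cdot H}$ for $R\in\mathscr D_j$. The region $|u_1|>M$ contributes at most $CM^{-\alpha_1}$. The region $|u_1|\le M^{-1}$ contributes at most $CM^{-1}$, because
$$\iint_{[0,2]^2}(zz')^{-(1+\alpha_1)/2}|z-z'|^{-(q-1)\alpha_1}\,dz\,dz'<\infty.$$
Now apply Lemma 2.6(d). ∎

*Proof of Theorem 5.1.* The lower limit is invariant under the map $\mathscr W\mapsto2^{-d/2}\mathscr W(2\,\cdot)$. This map shifts the restrictions of $\mathscr W$ to dyadic annuli, which are independent and, after rescaling, identically distributed. It is therefore ergodic, and the lower limit is a constant $\ell\in[0,\infty]$.

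Put $\varepsilon_n:=(\log n)^{-h}(\log\log n)^{h(m-1)+\kappa}$. For fixed $a>0$, we have $\Phi(a\varepsilon_n)\sim Ca^{-1/h}\log n$.

If $a$ is small, Theorem 2.1 gives $\mathbf P(\|Z_{e^n}\|_\infty\le a\varepsilon_n)\le n^{-2}$ for large $n$. The Borel–Cantelli lemma and the monotonicity of the supremum in $T$ imply $\ell>0$.

If $a$ is large, Theorem 2.2 gives $\mathbf P(\|Z\|_\infty\le a\varepsilon_n)\ge1/n$ for large $n$. Let $T_n:=e^{n^2}$, and let $X_n$ be the localization of $Z_{T_n}$ with $M=e^{n-1}$. It depends only on the restriction of $\mathscr W$ to
$$e^{n^2-n+1}<|u_1|\le e^{n^2+n-1}.$$
These regions are disjoint, so the $X_n$ are independent. By Lemma 5.2, the probabilities $\mathbf P(\|Z_{T_n}-X_n\|_\infty>a\varepsilon_n)$ are summable. Hence $\sum_n\mathbf P(\|X_n\|_\infty\le2a\varepsilon_n)=\infty$. The two Borel–Cantelli lemmas show that $\|Z_{T_n}\|_\infty\le3a\varepsilon_n$ infinitely often, so $\ell<\infty$. ∎

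### 5.2. Nonlinear functionals of long-range dependent fields

For $i\in\mathbb N_0^d$, let $Y_i:=\sigma^{-1}I_1(g_1(i,\cdot))$, where $g_1$ is as in Section 2.4 and $\sigma$ is chosen so that $Y_i$ has unit variance. These variables are the unit increments of an fBs with Hurst vector $\mathbf 1-\alpha/2$. Every Hurst vector in $(1-\frac1{2q},1)^d$ arises in this way.

Let $f=\sum_{a\ge q}f_aP_a\in L^2(\gamma)$ with $f_q\ne0$. Pakkanen and Réveillac [19] showed, under a summability condition on the $f_a$, that the rescaled partial sums of $f(Y_i)$ converge in probability to a multiple of the Hermite sheet driven by the same white noise. We use their coupling, together with multilinear interpolation, and add a polynomial rate. Constants may now also depend on $f$.

**Theorem 5.3 (Partial sums).** *With $\ell$ as in Theorem 5.1, almost surely,*
$$\liminf_{n\to\infty}\frac1{\Psi(n)}\max_{k\le n\mathbf 1}\Big|\sum_{0\le i\le k-\mathbf 1}f(Y_i)\Big|=|f_q|\,\sigma^{-q}\,\ell.$$

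*Proof.* The field $U(t):=\int_{[0,t)}f(Y_{\lfloor y\rfloor})\,dy$ is the multilinear interpolation of the partial sums. The maximum in the statement therefore equals $\sup_{[0,n]^d}|U|$.

The component of $T^{-|H|}U(T\,\cdot)$ in the $q$th chaos is $f_q\sigma^{-q}$ times the discretization of $Z_T$ from Lemma 2.4. Let $F_T$ be the sum of the higher components. By (2.3), the correlation $\rho(y,y')$ of $Y_{\lfloor y\rfloor}$ and $Y_{\lfloor y'\rfloor}$ satisfies $0\le\rho\le\min(1,CK(y-y'))$. Hence, for $\epsilon=0$ and for all small $\epsilon>0$,
$$\mathbf E[F_T(R)^2]\le CT^{-2|H|}\iint_{TR\times TR}\rho^{\,q+\epsilon}\le CT^{-\epsilon|\alpha|}\iint_{R\times R}K^{q+\epsilon}.$$
Combining this with (2.1) and Lemmas 2.4 and 2.6(d), we get
$$\mathbf E\sup_{[0,T]^d}|U-f_q\sigma^{-q}Z|\le CT^{|H|-c}.$$
By the Borel–Cantelli lemma along $T=2^n$, this supremum is almost surely $o(T^{|H|-c/2})$, and hence $o(\Psi(T))$. Since $\Psi(n+1)/\Psi(n)\to1$, the assertion follows from Theorem 5.1. ∎
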